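\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\newcommand{\C}{\mathbf C}
\newcommand{\R}{\mathbf R}
\newcommand{\pp}{P^2(\C)}
\newtheorem*{theorem}{Theorem}
\newtheorem*{deformation}{Deformation}
\newtheorem*{lemma}{Lemma}
\newtheorem*{sard}{A Sard lemma}
\newcommand{\heading}[1]{\bigskip\noindent\textbf{#1}\par\nobreak\smallskip}
\newcommand{\step}[1]{\medskip\noindent\emph{#1}}

\title{Entire curves avoiding a plane quartic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the Green--Griffiths--Lang conjecture for the complement of almost
every quartic in $\pp$: its entire curves lie in the bitangents and the flex
tangents.

\smallskip\noindent
\textsc{R\'esum\'e.} Pour presque toute quartique de $\pp$, les courbes
enti\`eres du compl\'ementaire sont contenues dans les bitangentes et les
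tangentes d'inflexion.
\end{abstract}

\maketitle

An \emph{entire curve} is a nonconstant holomorphic map defined on $\C$. Let
$D$ be a smooth curve in $\pp$ of degree at least $4$. The logarithmic
Green--Griffiths--Lang conjecture predicts that a single algebraic curve
contains all the entire curves of $\pp\setminus D$. From degree $5$ on,
Kobayashi expects a generic $D$ to leave none at all. Zaidenberg \cite{Za}
found smooth quintics with this property, and Duval's hyperbolic sextic
surface \cite{Du} is built on a reducible one. For general $D$, jet
differentials now reach degree $11$ \cite{CHLX}. Guo, Hou and Xie \cite{GHX}
have just proved Kobayashi's conjectures for almost every hypersurface of
large dimension, and they announce the case of almost every plane curve of
degree at least $5$.

In degree $4$ entire curves do exist, since a bitangent or a flex tangent
meets $D$ in at most two points. Brody's lemma, on which \cite{Du} and
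\cite{GHX} rely, no longer helps: the limit curve may fall into one of these
lines. Algebraic degeneracy is known for normal crossing quartics with at
least three components \cite{NWY}. For a very general smooth quartic, Chen,
Riedl and Yeong \cite{CRY} have dealt with the algebraic curves. As far as we
know, no smooth quartic was known to satisfy the conjecture. We show that
almost all of them do.

\begin{theorem}
For almost every quartic $D$ in $\pp$, each entire curve of $\pp\setminus D$
is contained in one of the $28$ bitangents or one of the $24$ flex tangents
of $D$.
\end{theorem}

Here ``almost every'' refers to Lebesgue measure on quartic forms. We do not
reach every smooth quartic, nor a Zariski open set of them. The list of lines
cannot be shortened. The degree cannot be lowered either, as the complement
of a smooth cubic contains Zariski dense entire curves \cite{BL}.

The proof shows that an entire curve follows the variations of $D$ to first
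order, with a small velocity. For algebraic curves this is the starting point
of the method of Clemens, Ein and Voisin (see \cite{Vo,Ch}). Holomorphic
families of entire curves were considered in \cite{DPP}. The idea of
extracting such velocities from a set of equations of positive measure comes
from \cite{GHX}, where discs are approximated by rational maps. Those form
families of exponential complexity, so that many parameters are needed.

We use implicit equations instead. The entire curve satisfies a differential
equation, so it is approximated by algebraic curves from a family of
\emph{polynomial} complexity. A quantitative Sard lemma, in the spirit of
Yomdin \cite{YC} and of Lipschitz equisingularity \cite{Mo}, moves these
curves along with $D$. The motion passes to the entire curve, whatever its
growth. It produces a slowly moving line through the curve, with constant
cross-ratios. This line and these cross-ratios are the ones found in
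\cite{CRY} for algebraic curves.

\medskip
We shall use three known results. The first goes back to Green and Griffiths
\cite{GG} and is due in general to Demailly \cite{De}; see \cite{CDDR,DL} for
the logarithmic case.

\smallskip
\emph{If $D$ is smooth of degree at least $4$, there is a nonzero logarithmic
jet differential on $(\pp,D)$ vanishing along an ample divisor. It vanishes
on every entire curve of $\pp\setminus D$.}

\smallskip
The second is \cite[Theorem 1.3]{CRY}.

\smallskip
\emph{Let $D$ be a very general quartic, and $\Gamma\neq D$ an irreducible
curve which is neither a bitangent nor a flex tangent. If the normalization
of $\Gamma$ has genus $g$ and $i$ points over $D$, then
$2g-2+i\geq\frac12\deg\Gamma$.}

\smallskip
Such a curve carries no entire curve avoiding $D$. So we only have to exclude
Zariski dense entire curves. The third result is effective quantifier
elimination, by cylindrical decomposition \cite[Chapters 5 and 11]{BPR}.

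\smallskip
\emph{Fix the number of real variables, free or bound. A set defined by a
first order formula in at most $n$ polynomials of degree at most $n$, where
$n\geq2$, can be defined without quantifiers by at most $n^C$ polynomials of
degree at most $n^C$. The exponent $C$ depends only on the number of
variables.}

\smallskip
We then say that the set has complexity $n^C$. Such a set has a section of
complexity $n^C$ over its projection to a line. A function of one variable of
complexity $n^C$ has a derivative of complexity $n^C$. Up to finitely many
points, its domain is a union of at most $n^C$ intervals on which it is $C^1$
and monotone. Here and below, $C$ may change from line to line.

\heading{Normalization}

Let $S_m$ be the space of forms of degree $m$ in $X=(X_0,X_1,X_2)$. Dot and
cross products on $\C^3$ are bilinear, and $|\cdot|$ is the Hermitian norm.
Let $F\in S_4$ define a smooth quartic $D$, and suppose that a Zariski dense
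entire curve avoids $D$. It lifts to an entire map $x=(x_0,x_1,x_2)$ with
$F(x)=1$. In particular
\[
|x|\geq 1/C,\qquad |\nabla F(x)|\geq |x|^3/C .
\]

Put $\xi=x_1/x_0$ and $y=x_2/x_0$. The jet differential also vanishes on all
reparametrizations of the curve by polynomials. Write it, by the chain rule,
as a polynomial in $\xi',\xi'',\dots$ whose coefficients depend on $\xi$ and
on the $d^jy/d\xi^j$. These coefficients vanish on the curve, which gives a
nontrivial polynomial equation
\[
R(\xi,y,dy/d\xi,\dots,d^ky/d\xi^k)=0 .
\]
Take $k$ minimal, then the degree in the last variable minimal. The
derivative $R_k$ of $R$ in its last variable is then not identically zero on
the curve. Choose $z_0$ where $x_0$, $\xi'$ and $R_k$ are nonzero, and
replace $x(z)$ by $x(z_0+e^z-1)$. The three quantities are now nonzero at the
origin. Moreover the mean $T(r)$ of $\log|x|$ on $|z|=r$ is at least $r/C$
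for large $r$.

By Borel's growth lemma there are arbitrarily large $r$ such that
$T(r+7rT(r)^{-1/4})\leq2T(r)$. We keep only these, and put
\[
N=\lceil T(r)\rceil,\qquad r_j=r(1+jN^{-1/4})\quad(0\leq j\leq7).
\]
From now on $N$ is large and constants do not depend on it. We have:
\begin{gather}
|x|,\,|x'|\leq e^{N^2}\ \text{ on } |z|\leq r_6; \label{size}\\
\text{a nonzero linear form in $x$ has at most $N^2$ zeros in $|z|\leq r_6$};
\label{zeros}\\
\log^+(|x'|/|x|)\text{ has mean $O(\log N)$ on $|z|=s$, for $r_0\leq s\leq r_6$}.
\label{logder}
\end{gather}
The first follows from the formulas of Poisson and Cauchy. For the second,
choose three points of the unit disc where the values of $x$ span $\C^3$. A
linear form of norm $1$ is at least $1/C$ at one of them, and we apply the
Poisson--Jensen formula there. The third is the lemma on the logarithmic
derivative \cite[Lemma 2.3]{Ha}, applied to the $x_i$.

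\medskip
If $x$ moved with its equation $F+t\delta=1$, its velocity $V$ would satisfy
$dF_x(V)=-\delta(x)$. The component of $V$ normal to the curve would be the
holomorphic function $\det(x,x',V)$. The next statement provides such a
function.

\begin{deformation}
For almost every $F$, the following holds for every $x$ as above and all
large $N$. There is a holomorphic map $\lambda$ from the disc $|z|<r_4$ to
the dual of $S_4$, and a set of radii of total length at most $1/N$, with the
following property. At each point of a circle $|z|=s<r_4$ whose radius is not
in this set, there is a linear map $V\colon S_4\to\C^3$ such that
\begin{gather*}
dF_x(V(\delta))=-\delta(x),\qquad |V(\delta)|\leq Ce^{\sqrt N}|x|\,|\delta|,\\
|\lambda(\delta)-\det(x,x',V(\delta))|\leq Ce^{-N^3}|\delta| .
\end{gather*}
\end{deformation}

We call these circles \emph{good}. The theorem follows from this statement,
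which is proved last, and from the following one.

\begin{lemma}
No Zariski dense entire curve admits such deformations for arbitrarily large
$N$.
\end{lemma}

Suppose that $x$ does.

\step{The basic estimate.}
Put $\Phi=e^{\sqrt N}(1+|x'|/|x|)$. Let $w$ be a vector with $dF_x(w)=0$. As
$dF_x(x')=0$ too, Euler's identity gives
$x'\times w=\frac14\det(x,x',w)\nabla F(x)$. Hence
$|\det(x,x',w)|\leq C|x'||w|/|x|^3$. Apply this to $w=V(\delta)+Mx$, where
$M$ is a $3\times3$ matrix. At each point of a good circle we get
\begin{equation}\label{basic}
|\lambda(\delta)+\det(x,x',Mx)|\leq C(|\delta|+|M|)\,\Phi/|x|
\quad\text{if }\ \delta(x)=dF_x(Mx).
\end{equation}
The error $e^{-N^3}$ has been absorbed by \eqref{size}.

For a matrix $M$, let $\delta_M$ be the quartic form $dF_X(MX)$. For a cubic
monomial $P$, put
\[
\lambda_P=(\lambda(X_0P),\lambda(X_1P),\lambda(X_2P)),\qquad
b_P=x\times\lambda_P .
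\]
The components of $b_P$ are the values of $\lambda$ on the forms
$(x_iX_j-x_jX_i)P$, which vanish at $x$. Similarly, for a second cubic
monomial $P_1$, the product $b_P\cdot\lambda_{P_1}$ is the value of $\lambda$
on $(b_P\cdot X)P_1$, which vanishes at $x$. For constant $M$, \eqref{basic}
therefore gives on good circles
\begin{equation}\label{three}
|\lambda(\delta_M)+\det(x,x',Mx)|\leq \frac{C\Phi}{|x|},\qquad
|b_P|\leq C\Phi,\qquad
|b_P\cdot\lambda_{P_1}|\leq \frac{C\Phi^2}{|x|}.
\end{equation}
Apply Poisson's formula on a good circle between $r_3$ and $r_4$, using
\eqref{logder}. We find $\log|b_P|\leq CN^{3/4}$ on $|z|\leq r_2$. So $b_P$
and $b_P'$ are bounded by $e^{N^{4/5}}$ on $|z|\leq r_1$.

Now fix a good circle $\gamma$ between $r_0$ and $r_1$, and put
$\Psi=e^{N^{4/5}}(1+|x'|/|x|)$. A sequence of holomorphic functions, indexed
by $N$, is \emph{negligible} if it is bounded by $\Psi^C/|x|$ on $\gamma$. On
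$\gamma$ the mean of $\log\Psi$ is $o(N)$, and that of $\log|x|$ is at least
$N-1$. By Poisson's formula, a negligible sequence is bounded by $e^{-N/3}$
on the unit disc.

\step{Passing to formal series.}
Fix a nonprincipal ultrafilter on our values of $N$. The sequences $(c_N)$
with $\lim N^{-1}\log|c_N|\leq0$ form a valuation ring in the ultrapower of
$\C$. Its residue field $K$ is an algebraically closed extension of $\C$. A
sequence belongs to the maximal ideal when the limit is negative.

On a good circle of radius between $1$ and $2$ we have
$|\lambda|\leq Ce^{\sqrt N}$. So the Taylor series of $\lambda$ at the origin
define a formal series with coefficients in $K$, still denoted by $\lambda$.
The same holds for any polynomial in $x$, $\lambda$ and their derivatives,
and the negligible ones become zero. We work in the algebraic closure of
$K((z))$, whose constants for $d/dz$ are the elements of $K$. The point $[x]$
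lies on no algebraic curve defined over $K$. Indeed, expanding an equation in
a basis of $K$ over $\C$ would give an equation over $\C$.

Put $\omega=x\times x'$. By \eqref{three} we have the formal identities
\begin{equation}\label{formal}
\lambda(\delta_M)=-\omega\cdot Mx,\qquad b_P\cdot\lambda_{P_1}=0 .
\end{equation}
By linearity the first holds for matrices over our field. Some $b_P$ is
nonzero. Otherwise $\lambda$ would kill every form vanishing at $x$. Take $M$
such that $dF_x(Mx)=0$ and $Mx$ is not parallel to $x'$. Then $\delta_M$
vanishes at $x$ while $\omega\cdot Mx\neq0$, which contradicts
\eqref{formal}.

Fix such a $b=b_P$, and let $\ell$ be the line $b\cdot X=0$. It passes
through $[x]$. By \eqref{formal}, $\lambda(\delta)$ depends only on the
restriction of $\delta$ to $\ell$. Only finitely many lines meet $D$ in at
most two points, and they are defined over $\C$. So $\ell$ meets $D$ in three
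or four distinct points. In both cases we shall put $[x]$ on a curve defined
over $K$.

\step{The case of four points.}
We follow Nevanlinna's proof for three small functions. After a constant
change of coordinates, $b_2$ and $c=F(0,b_2,-b_1)$ are nonzero formal series.
Write
\[
c^3F(b_2X_0,\,b_2X_1,\,-b_0X_0-b_1X_1)=\prod_{i=1}^4(cX_1-a_iX_0).
\]
The $a_i$ are the roots of a monic polynomial whose coefficients are
polynomials in $b$. Let $\Delta$ be its discriminant and put $g=cb_2\Delta$,
a nonzero formal series. The quantities $L_i=cx_1-a_ix_0$ satisfy
\begin{equation}\label{product}
L_1L_2L_3L_4=c^3b_2^4 .
\end{equation}
Put
\[
A=(a_2-a_3)L_1,\quad B=(a_3-a_1)L_2,\quad E=(a_1-a_2)L_3,\quad
\Theta=(AB'-A'B)L_4 .
\]
All these formulas make sense formally, and also for each $N$ at the points
where $g\neq0$.

Call a quantity on $\gamma$ \emph{tame} if it is bounded by $\Psi^C|g|^{-C'}$
for some constants $C,C'$. The following are tame:
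\[
b,\quad b',\quad a_i,\quad a_i',\quad \frac1{a_i-a_j},\quad \frac1c,\quad
\frac1{b_2},\quad \frac{|x'|}{|x|},\quad \frac{L_i'}{|x|}.
\]
One recovers $x$ linearly from any two of the $L_i$, with tame coefficients.
So $|x|/L_i$ is tame, except perhaps for the smallest of the $L_i$. Hence
three of the $L_i'/L_i$ are tame, and so is the fourth by \eqref{product}.

As $A+B+E=0$, the Wronskians of $(A,B)$, $(B,E)$ and $(E,A)$ are equal. By
symmetry, suppose that $L_3$ is the largest of $L_1,L_2,L_3$ at a given point
of $\gamma$. Then
\[
\Theta=(a_2-a_3)(a_3-a_1)\Big(\frac{B'}B-\frac{A'}A\Big)\frac{c^3b_2^4}{L_3},
\]
so $|x|\Theta$ is tame. Thus $|g^q\Theta|\leq\Psi^C/|x|$ on $\gamma$, for a
fixed integer $q\geq1$ and for every ordering of the roots.

Since $\Delta a_i'$ is a polynomial in $b$, $b'$ and the roots, the
elementary symmetric functions of the $24$ values of $g^q\Theta$ are
polynomials in $b,b',x,x'$. They are negligible, so they vanish formally.
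Hence $\Theta=0$ for every ordering, and $A/B$ is constant.

In other words, the cross-ratio of $[x]$ with any three points of
$\ell\cap D$ belongs to $K$. Then so does the cross-ratio of the four points.
The latter is not the same for all lines, since it degenerates at a simple
tangent. So $\ell$ lies on a curve of the dual plane defined over $K$. As
$[x]$ is determined by $\ell$ up to finitely many choices, it also lies on a
curve defined over $K$. This is a contradiction.

\step{The case of three points.}
Now $\ell$ is a simple tangent. Let $\mu$ be a nonzero linear form on $\ell$
vanishing at $x$. Taking $M$ of rank one with $Mx=0$, and then
$M=\mathrm{Id}$, we see from \eqref{formal} that $\lambda$ kills the binary
quartics
\begin{equation}\label{four}
\mu\,\partial_0F|_\ell,\quad \mu\,\partial_1F|_\ell,\quad
\mu\,\partial_2F|_\ell,\quad F|_\ell .
\end{equation}
These are independent. Indeed, the two derivatives of $F$ along $\ell$ are
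independent and vanish at the point of tangency. A transverse derivative does
not vanish there, because $D$ is smooth. Finally $\mu$ does not divide
$F|_\ell$, because $F(x)=1$. As binary quartics form a space of dimension
$5$, these conditions determine $\lambda$ up to a factor.

The tangent $\ell$ is simple and $[x]$ is not the point of tangency. So
$\ell$ is, locally, a regular algebraic function of the pair $(x,F)$. The
same is true of the cross-ratio $\chi(x,F)$ of $[x]$ with the three points of
$\ell\cap D$. Put $\omega_0=\partial_x\chi$ and $\lambda_0=-\partial_F\chi$.
We have $\omega_0\neq0$, as one sees by moving $x$ along $\ell$, and
$\omega_0\cdot x=0$ by homogeneity. The invariance of $\chi$ under $GL_3$
gives
\[
\lambda_0(\delta_M)=-\omega_0\cdot Mx .
\]
Adding to $F$ a form which vanishes on $\ell$ does not change $\chi$. So
$\lambda_0$ is also a nonzero linear form on binary quartics which kills
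\eqref{four}. Hence $\lambda$ is proportional to $\lambda_0$, and $\omega$ to
$\omega_0$. It follows that $\chi'=\omega_0\cdot x'=0$.

Thus $\ell$ lies on the dual curve of $D$ and $\chi$ belongs to $K$. Again
$[x]$ lies on a curve defined over $K$, a contradiction. \qed

\heading{Building the deformation}

We first move algebraic curves. For a form $Q$ and a multi-index $\alpha$,
write $Q^\alpha$ for the corresponding partial derivative. These derivatives
serve to handle multiple components.

Let $p\mapsto Q_p$ be a polynomial map from $\R^a$ to $S_m$. Let
$\delta\in S_4$ be a monomial, and let $0<\eta<1/2$ and $\Lambda\geq1$. Say
that $F$ is \emph{regular} for these data if, for \emph{every} $p$, there is
a form $\dot Q$ in the image of the differential at $p$ with the following
property. Whenever $X,Y\in\C^3$ have norm at most $1/\eta$ and
$Q_p^\alpha(X)=Q_p^\beta(Y)=0$, there are $V,W\in\C^3$ such that
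\begin{gather}
\dot Q^\alpha(X)+(dQ^\alpha_p)_X(V)=0,\qquad
\dot Q^\beta(Y)+(dQ^\beta_p)_Y(W)=0, \label{follow}\\
\begin{gathered}
|V|\leq\Lambda(|X|+\eta),\qquad |V-W|\leq\Lambda(|X-Y|+\eta),\\
|\delta(X)+dF_X(V)|\leq\Lambda(|F(X)|+\eta).
\end{gathered}\label{slow}
\end{gather}

\begin{sard}
Suppose that $m$ and the degree of $p\mapsto Q_p$ are at most $n$, where
$n\geq2$. In a given ball of $S_4$, the forms which are not regular have
measure at most $n^C\log(1/\eta)/\Lambda$. The constant $C$ depends only on
$a$ and on the ball.
\end{sard}

These forms make up a semialgebraic set. By Fubini it is enough to bound the
length of the set $I$ of real $t$ for which $F_t=F_0+t\delta$ lies in the
ball and is not regular. Over $I$, choose a parameter $p(t)$ at which
regularity fails. In particular it fails for
$\dot Q=\frac d{dt}Q_{p(t)}$, which is defined for all but finitely many $t$.
Choose $\alpha,\beta,X(t),Y(t)$ for which this $\dot Q$ admits no $V,W$. The
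number of variables is bounded in terms of $a$, so all these choices can be
made with complexity $n^C$.

For all but finitely many $t$, the indices $\alpha,\beta$ are locally
constant and $X,Y$ are differentiable. Then $V=dX/dt$ and $W=dY/dt$ satisfy
\eqref{follow}, so they violate \eqref{slow}. This means that one of the
functions $h=X$, $h=X-Y$ or $h=F_t(X)$ satisfies
$|dh/dt|>\Lambda(|h|+\eta)$. But each real coordinate of $h$ is bounded by
$C\eta^{-4}$ and is monotone on each of $n^C$ intervals. Therefore
\[
\int_I\frac{|dh/dt|}{|h|+\eta}\,dt\leq n^C\log(1/\eta),
\]
and Chebyshev's inequality concludes. \qed

\step{The auxiliary curves.}
Fix an order $k$ and a bound for the degree of $R$. Let $p$ consist of the
coefficients of $R$ and of variables $\xi,y_0,\dots,y_k,\sigma$. It ranges
over a fixed space $\R^a$. Define a derivation $\mathcal D$ on polynomials in
$p$, which kills the coefficients of $R$, by $\mathcal D\xi=1$,
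$\mathcal Dy_i=y_{i+1}$ for $i<k$, and
\[
\mathcal Dy_k=-\sigma\Big(\frac{\partial R}{\partial\xi}
+\sum_{i<k}y_{i+1}\frac{\partial R}{\partial y_i}\Big),\qquad
\mathcal D\sigma=-\sigma^2\,\mathcal DR_k .
\]
Along a solution of $R=0$, with $\sigma=1/R_k$, this is $d/d\xi$. It raises
degrees by a bounded amount.

For $Q\in S_m$ consider the linear conditions
\begin{equation}\label{pade}
\mathcal D^j\big(Q(1,\xi,y_0)\big)(p)=0,\qquad 0\leq j<\dim S_m-1 .
\end{equation}
They have a nonzero solution. Their matrix $G(p)$ has size $O(m^2)$ and
entries of degree $O(m^2)$. Expand the adjugate of $s\,\mathrm{Id}+G^*G$ in
powers of $s$. Its first nonzero coefficient is a multiple of the orthogonal
projection onto $\ker G$. The columns of all the coefficients thus give
$O(m^4)$ polynomial maps $p\mapsto Q_p$, of degree $O(m^4)$. For every $p$,
one of them gives a nonzero solution of \eqref{pade}. These maps depend only
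on $m$, on $k$ and on the bound for the degree of $R$.

For each integer $N$ we now take
\[
m=N^7,\qquad \Lambda=e^{\sqrt N},\qquad \varepsilon=e^{-N^4},\qquad
\eta=e^{-N^5}.
\]
In a ball of $S_4$, the forms which fail to be regular for one of these maps
and one monomial $\delta$ have measure at most $N^Ce^{-\sqrt N}$. This is
summable, and there are only countably many orders and degrees. By
Borel--Cantelli, almost every $F$ has the following property: for each order
and degree, it is regular for all these maps and monomials once $N$ is large.

Fix such an $F$, and a curve $x$ as in the normalization. Let $p$ be the
parameter of $x$ at the origin, and $Q=Q_p$ a nonzero solution of
\eqref{pade} given by one of our maps. Multiplying the map by a constant does
not affect regularity, so we may assume that the maximum of $|Q|$ on the unit
sphere is $1$. The function $Q(x)$ vanishes to order at least $m^2/2$ at the
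origin. It is bounded by $e^{mN^2}$ on $|z|\leq r_6$. By the Schwarz lemma,
\begin{equation}\label{small}
|Q(x)|\leq e^{-4mN^6}\quad\text{on }|z|\leq r_5 .
\end{equation}

\step{The nearby sheets.}
For this step only, choose unitary coordinates such that $|Q(0,0,1)|=1$.
Cauchy's inequalities on the circle $|X_2|=\sqrt m\,|(X_0,X_1)|$ show that
the roots of $Q(X_0,X_1,\cdot)$ have modulus at most $4\sqrt m\,|(X_0,X_1)|$.
The discriminant in $X_2$ of the reduced form of $Q$ is a product of at most
$m^2$ linear forms in $(X_0,X_1)$. Let $Z$ be the set of its zeros along $x$
in $|z|\leq r_6$. By \eqref{zeros}, $Z$ has at most $N^{16}$ points.

Consider the points $u$ of the lattice $\varepsilon(\mathbf Z+i\mathbf Z)$
with $|u|\leq r_4+\varepsilon$. Call $u$ \emph{free} if its distance to $Z$
exceeds $4\varepsilon$. For free $u$, the roots $\zeta_1,\dots,\zeta_m$ of
$Q(x_0,x_1,\cdot)$ are holomorphic on $|z-u|\leq4\varepsilon$. The
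subharmonic functions $\log|x_2-\zeta_i|$ are at most $2N^2$ there, and their
sum is $\log|Q(x)|$. By \eqref{small}, one of them has mean at most $-4N^6$
on the boundary. By Poisson's formula it is at most $-N^6$ on
$|z-u|\leq2\varepsilon$.

For this root put $X_u=(x_0,x_1,\zeta_i)$. On the disc $B_u$ of centre $u$
and radius $\varepsilon$, Cauchy's inequality gives
\begin{equation}\label{sheet}
Q(X_u)=0,\qquad |X_u-x|+|X_u'-x'|\leq\eta .
\end{equation}
The map $[X_u]$ is not constant, since $x_1/x_0$ is not.

\step{Their velocities.}
Fix a monomial $\delta$, and let $\dot Q$ be the form given by regularity.
The map $X_u$ parametrizes part of an irreducible component of $Q=0$. Some
derivative $Q^\alpha$ vanishes to order exactly one on that component. Then
$\nabla Q^\alpha(X_u)$ is not identically zero, and it is orthogonal to $X_u$
and $X_u'$. So $X_u\times X_u'=\theta\,\nabla Q^\alpha(X_u)$ for a
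meromorphic function $\theta$ on $B_u$. Put
\[
\nu_u=-\theta\,\dot Q^\alpha(X_u).
\]
Outside a discrete set we have $\nu_u=\det(X_u,X_u',V)$, for \emph{any}
vector $V$ satisfying the first equation of \eqref{follow} at $X=X_u(z)$.

By \eqref{size} and the first inequality of \eqref{slow},
$|\nu_u|\leq e^{4N^2}$. In particular $\nu_u$ is holomorphic. If $u$ and $v$
are free, apply the second inequality to $X=X_u(z)$ and $Y=X_v(z)$. With
\eqref{sheet} it gives
\begin{equation}\label{match}
|\nu_u-\nu_v|\leq e^{4N^2}\eta\quad\text{on }B_u\cap B_v .
\end{equation}
Finally, take $X=Y=X_u(z)$. As $F(x)=1$, the third inequality and
\eqref{sheet} give $|\delta(x)+dF_x(V)|\leq3\Lambda$. We cancel this defect
by adding to $V$ a multiple of $x$, which does not change $\det(x,x',V)$. At
every point of $B_u$ (by continuity on the discrete set) we obtain a vector
$V$ with
\begin{equation}\label{local}
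dF_x(V)=-\delta(x),\qquad |V|\leq C\Lambda|x|,\qquad
|\nu_u-\det(x,x',V)|\leq e^{4N^2}\eta .
\end{equation}

\step{Gluing.}
Put $\nu_u=0$ when $u$ is not free. Let $(\varphi_u)$ be a partition of unity
subordinate to the $B_u$, with gradients at most $C/\varepsilon$, and put
$\tilde\nu=\sum\varphi_u\nu_u$ on $|z|<r_4$. At distance more than
$5\varepsilon$ from $Z$, \eqref{match} gives
$|\bar\partial\tilde\nu|\leq Ce^{4N^2}\eta/\varepsilon$. The remaining set
has area at most $CN^{16}\varepsilon^2$, and on it
$|\bar\partial\tilde\nu|\leq Ce^{4N^2}/\varepsilon$.

Subtract from $\tilde\nu$ the Cauchy transform of $\bar\partial\tilde\nu$
over the disc $|z|<r_4$. We obtain a holomorphic function $\nu$. At distance
at least $\sqrt\varepsilon$ from $Z$, the correction is bounded by
\[
Ce^{4N^2}\big(r_4\,\eta/\varepsilon+N^{16}\sqrt\varepsilon\big)\leq e^{-N^3}.
\]
At such a point, \eqref{match} and \eqref{local} provide a vector $V$ with
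\[
dF_x(V)=-\delta(x),\qquad |V|\leq C\Lambda|x|,\qquad
|\nu-\det(x,x',V)|\leq2e^{-N^3}.
\]

Set $\lambda(\delta)=\nu$ and $V(\delta)=V$ for each monomial $\delta$, and
extend both by linearity. The set $Z$ does not depend on $\delta$. The radii
of the circles passing within $\sqrt\varepsilon$ of $Z$ form a set of length
at most $2N^{16}\sqrt\varepsilon\leq1/N$. This is the required deformation,
and the theorem is proved. \qed

\medskip
The construction works unchanged for curves of degree $d\geq5$. The factor
$1/|x|$ in \eqref{basic} becomes $|x|^{3-d}$, so all the $b_P$ are negligible
and the contradiction comes at once. Together with the bound
$2g-2+i\geq(d-4)\deg\Gamma$ of \cite{Ch}, this recovers the absence of entire
curves in the complement of almost every such curve, as announced in
\cite{GHX}. In higher dimension a single differential equation no longer
confines the curve to a family with finitely many parameters, and the
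argument does not apply.

\end{document}
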